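\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{rem}{Remark}[section]
\newcommand{\diver}{\operatorname{div}}
\newcommand{\en}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Energy-conserving solutions for the generic impact\\
of an elastic body on a rigid obstacle}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider an isotropic, linearly elastic body which hits a rigid
frictionless obstacle. Contact obeys the Signorini conditions, and no
viscosity or regularization is present. We prove that global weak solutions
satisfying the exact energy balance at every time exist whenever the first
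contact occurs with nonzero speed at a single nondegenerate point. This
condition is open and dense among smooth impacts, and nothing is assumed on
the later evolution of the contact. For each such impact there are infinitely
many conservative solutions, and every sufficiently small continuous loss of
energy can also be prescribed. The solutions are obtained by convex
integration, with concentrated pressures travelling between the Rayleigh and
the shear speed. The energy needed by this construction is extracted from the
impact itself, through a self-similar layer at the supersonic edge of the
contact region. The results hold in two and three space dimensions.
\end{abstract}

\section{Introduction}
The impact of an elastic body on a rigid obstacle is a basic problem of contact
mechanics, and its variational formulation is classical \cite{DL,EJK}. Its
analysis is difficult because the contact pressure and the gap between body and
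obstacle must have zero product, while the energy estimate gives only weak
convergence of the two factors. The power of the contact forces is even less
regular. Thus, although a fixed frictionless obstacle formally does no work,
conservation of energy is not a consequence of the weak formulation.

These difficulties are reduced by viscosity. Existence results for viscoelastic
bodies can be found in \cite{EJK,KS,SS} and, at large strains, in \cite{CGK}.
Without viscosity, the theory mainly concerns the scalar wave equation. Lebeau
and Schatzman \cite{LS} proved existence, uniqueness and conservation of energy
in a half-space, and Kim \cite{Kim} proved existence in bounded domains. For the
system of elasticity, an existence result was announced in the note \cite{CQ},
but the later literature continues to treat even the existence of weak
solutions as open, see e.g.\ \cite{ADG}. We know of no result giving global
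energy-conserving solutions for an open class of impacts, or for a ball thrown
against a plane.

Here we study the system
\begin{equation}\label{system}
\begin{cases}
u_{tt}-\diver\sigma(u)=f & \text{in }\Omega,\\
\sigma(u)n=-pn,\quad p\ge0,\quad w:=g-u\cdot n\ge0,\quad pw=0 & \text{on }\Gamma,\\
u=0 & \text{on }\Gamma_D,\\
\sigma(u)n=0 & \text{on }\partial\Omega\setminus(\Gamma\cup\Gamma_D),
\end{cases}
\end{equation}
for $t\in(0,T)$, with $u(0)=u_0$ and $u_t(0)=u_1$. The unknowns are the
displacement $u$ and the pressure $p$. The stress is
$\sigma(u)=\lambda(\diver u)I+\mu(\nabla u+\nabla u^T)$, the density is one, $n$
is the outer normal, $g$ is the distance of the obstacle in the reference
configuration, and $w$ is the gap. Our contributions are:
\begin{itemize}
\item existence, on any time interval, of weak solutions of \eqref{system} with
the exact energy balance, for every impact whose first contact is
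nondegenerate, together with a proof that such impacts are generic;
\item non-uniqueness of conservative solutions for each of these impacts, in
contrast with the scalar result of \cite{LS}.
\end{itemize}

We use convex integration with subsolutions and prescribed energy, in the
spirit of De Lellis and Sz\'ekelyhidi \cite{DS}. A subsolution is a motion in
which the obstacle pushes across a positive gap. We close the gap by means of a
classical effect: a load travelling between the Rayleigh and the shear speed
draws the surface towards itself \cite{CH}. Contact waves in this range of
speeds were found by Comninou and Dundurs \cite{CD}, and the exponentially small
width of our loads is the critical scaling of Cioranescu and Murat \cite{CM}.

Closing the gap costs an energy proportional to $\int_\Gamma pw$. The main issue
is to pay this cost without ever exceeding the available energy. Nothing can be
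saved in advance, because admissible solutions coincide with the free motion
until the first contact (Remark \ref{rem:ws}). We exploit the fact that the
contact region initially spreads faster than the elastic waves \cite{TR}. A thin
self-similar layer at its edge absorbs more energy than it costs, from the
first instant on. This layer plays the role of the mixing zone in
Sz\'ekelyhidi's solutions for the flat vortex sheet \cite{Sz}.

Section 2 fixes the notation. Section 3 contains the weak formulation and the
computation for a moving load. The theorems are stated and proved in Section 4,
and Section 5 lists the questions that remain open.

\section{Notation}
Let $\Omega\subset\mathbb R^d$, $d=2,3$, and let $\Gamma^\circ$ be the interior
of $\Gamma$ in $\partial\Omega$. Near $\partial\Omega$ we use the coordinates
$(x',z)$, where $x'$ is the nearest boundary point and $z$ is the distance from
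it. We set $H=L^2(\Omega;\mathbb R^d)$, with product $(\cdot,\cdot)$ and norm
$\|\cdot\|$, and
\[
V=\{v\in H^1(\Omega;\mathbb R^d):v=0\text{ on }\Gamma_D\},\qquad
a(u,v)=\int_\Omega\sigma(u):\nabla v,\qquad \gamma v=-v\cdot n|_\Gamma .
\]
The norms of $H^s(\Gamma)$ and $L^\infty(\Gamma)$ are written $|\cdot|_s$ and
$|\cdot|_\infty$, and $X$ is the dual of $H^{1/2}(\Gamma)$. Under Assumption
{\bf A0} below, $\gamma$ maps $V$ onto $H^{1/2}(\Gamma)$. The energy space is
$\cW=C^0([0,T];V)\cap C^1([0,T];H)$, and
\[
\en{u(t)}=\|u(t)\|_{H^1}+\|u_t(t)\|,\qquad
E[u](t)=\tfrac12\|u_t(t)\|^2+\tfrac12a(u(t),u(t)).
\]
The wave speeds are $c_p=\sqrt{\lambda+2\mu}$ and $c_s=\sqrt\mu$. Throughout,
$\theta=(d-1)/4$. The Agmon inequality for $d=3$ and the Sobolev inequality for
$d=2$ give
\begin{equation}\label{agmon}
|v|_\infty\le C|v|_{1/2}^{1-\theta}|v|_{3/2}^{\theta}.
\end{equation}
The letter $C$ stands for constants which do not depend on the parameters being
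sent to a limit.

\section{Formulation of the problem}
\subsection{Weak solutions and energy balance}
For $u,\varphi\in\cW$ let
\[
\mathcal B_t(u,\varphi)=(u_t(t),\varphi(t))-(u_1,\varphi(0))
+\int_0^t\bigl(a(u,\varphi)-(u_t,\varphi_t)-(f,\varphi)\bigr).
\]
A \emph{weak solution} of \eqref{system} is a function $u\in\cW$ which takes the
initial data, satisfies $g+\gamma u\ge0$, and fulfils the usual variational
inequality
\begin{equation}\label{vi}
\mathcal B_t(u,v-u)\ge0\qquad\text{for all }t\in[0,T]\text{ and all }v\in\cW
\text{ with }g+\gamma v\ge0 .
\end{equation}
The energy supplied by the obstacle up to time $t$ is
\[
\cE[u](t)=E[u](t)-E[u](0)-\int_0^t(f,u_t).
\]
We call a weak solution \emph{admissible} if $\cE[u]\le0$ and
\emph{conservative} if $\cE[u]\equiv0$.

For a given pressure $p$, we denote by $u[p]$ the solution of the linear problem
\begin{equation}\label{linear}
\langle u_{tt},v\rangle+a(u,v)=(f,v)+\langle p,\gamma v\rangle\quad\forall v\in V,
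\qquad u(0)=u_0,\quad u_t(0)=u_1 .
\end{equation}
We write $u[p]=u^0+y[p]$, where $u^0=u[0]$ is the \emph{free motion}, and
\[
w[p]=g+\gamma u[p],\qquad w^0=w[0],\qquad
J[p](t)=\langle p(t),w[p](t)\rangle,\qquad \cE[p]=\cE[u[p]] .
\]
The argument $p$ is omitted when it is clear. On an interval where $p$ is smooth
in time, the energy identity for \eqref{linear} reads
\begin{equation}\label{work}
\cE(t)-\cE(t')=J(t)-J(t')-\int_{t'}^t\langle p_t,w\rangle .
\end{equation}

\begin{rem}\label{rem:ws}
Suppose that $u^0_t\in\cW$, and that $w^0\ge c>0$ and $w^0_t$ is bounded on
$[0,\tau]\times\Gamma$. Then every admissible solution equals $u^0$ on
$[0,\tau]$. Indeed, for large $\Lambda$ we can use $v=u^0+u^0_t/\Lambda$ in
\eqref{vi} for $t\le\tau$. With $y=u-u^0$ we have
$\mathcal B_t(u,u^0_t)=\cE[u](t)-E[y](t)$, hence
\[
E[y](t)\le-\Lambda\mathcal B_t(u,y)\le-\Lambda(y_t(t),y(t))+\Lambda\int_0^t\|y_t\|^2 .
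\]
Since $\|y(t)\|^2\le t\int_0^t\|y_t\|^2$, Gronwall's lemma gives $y=0$.
\end{rem}

\subsection{Response of a half-space to a moving pressure}\label{sec:half}
For $0<c<c_s$ set
\[
\alpha=(1-c^2/c_p^2)^{1/2},\qquad \beta=(1-c^2/c_s^2)^{1/2},\qquad
R(c)=4\alpha\beta-(1+\beta^2)^2 .
\]
The function $R$ is positive for small $c$ and tends to $-1$ as $c\to c_s$. Its
largest zero is the Rayleigh speed $c_R$. From now on $c\in(c_R,c_s)$, so that
$R<0$.

In the half-space $\{z>0\}$, consider decaying solutions of
$u_{tt}=\diver\sigma(u)$ of the form $e^{i(x_1-ct)}\Phi(z)$. In the components
along $x_1$ and $z$, the profiles $\Phi$ are spanned by
$(i,-\alpha)e^{-\alpha z}$ and $(-i\beta,1)e^{-\beta z}$. Their stresses
$(\sigma_{1z},\sigma_{zz})$ at $z=0$ are $\mu(-2i\alpha,1+\beta^2)$ and
$\mu(i(1+\beta^2),-2\beta)$. For $d=3$ there is also the transverse profile
$e^{-\beta z}$, with stress $-\mu\beta$. Since $R\ne0$, the map from decaying
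profiles to boundary tractions is bijective. The pressure $e^{i(x_1-ct)}$
produces
\begin{equation}\label{profile}
\Phi(z)=\frac1{\mu R}\Bigl((1+\beta^2)(i,-\alpha)e^{-\alpha z}
+2\alpha(-i\beta,1)e^{-\beta z}\Bigr).
\end{equation}
The inward component of $\Phi(0)$ is $-\kappa(c)$, where
\[
\kappa(c)=\frac{\alpha(1-\beta^2)}{\mu|R|}>0 .
\]
Thus the surface moves against the pressure.

Let $Q(z)$ be the average in $x_1$ of the energy density of
$2\operatorname{Re}(e^{i(x_1-ct)}\Phi(z))$, and let $e(c)=\int_0^\infty Q\,dz$.
As $Q\ge c^2|\Phi|^2$ and $\alpha\ne\beta$, we have $e(c)\ge|R|^{-2}/C$ near
$c_R$. Therefore
\begin{equation}\label{resonance}
e(c)/\kappa(c)\to\infty\qquad\text{as }c\downarrow c_R .
\end{equation}
We fix a speed $\bar c\in(c_R,c_s)$ and set
\[
K=\frac{e(\bar c)}{2\kappa(\bar c)} .
\]

\section{Existence of conservative weak solutions}
We work under the following hypotheses.
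\begin{itemize}
\item[\bf A0] $\Omega$ is a bounded domain of class $C^\infty$. The set
$\Gamma\subset\partial\Omega$ is a compact $(d-1)$-dimensional submanifold with
smooth, possibly empty, boundary. The set $\Gamma_D\subset\partial\Omega$ is
closed, possibly empty, and disjoint from $\Gamma$.
\item[\bf A1] The Lam\'e constants satisfy $\mu>0$ and $d\lambda+2\mu>0$, and
$g\in C^\infty(\Gamma)$.
\item[\bf A2] $f\in C^1([0,T];H)$, $u_0,u_1\in V$, and $a(u_0,\cdot)$ is
continuous for the norm of $H$.
\end{itemize}
We extend $f$ to $[0,T+1]$ with the same regularity. By linear theory and local
elliptic regularity, $u^0\in C^2(H)\cap C^1(V)$ and
$\gamma u^0\in C^0(H^{3/2}(\Gamma))$. In particular $w^0$ is continuous. The last
hypothesis involves only the free motion.
\begin{itemize}
\item[\bf A3] (Nondegenerate impact.) There are $t_0\in(0,T)$ and
$x_0\in\Gamma^\circ$ such that $w^0(t_0,x_0)=0$ and $w^0>0$ at all other points
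of $[0,t_0]\times\Gamma$. Near $(t_0,x_0)$ the function $w^0$ is smooth,
$w^0_t(t_0,x_0)<0$, and the Hessian of $w^0(t_0,\cdot)$ at $x_0$ is positive
definite.
\end{itemize}
For instance, {\bf A3} holds for a ball in uniform translation towards a plane,
with $\Gamma$ a cap around the point of impact.

\begin{thm}\label{thm:main}
Assume {\bf A0}--{\bf A3}. Then \eqref{system} has infinitely many conservative
weak solutions on $[0,T]$. More generally, there is $\Theta_*\in C^0([0,T])$,
zero on $[0,t_0]$ and negative on $(t_0,T]$, with the following property. For
every continuous $\Theta$ with $\Theta_*\le\Theta\le0$, there are infinitely many
weak solutions such that
\[
E[u](t)=E[u](0)+\int_0^t(f,u_t)+\Theta(t)\qquad\text{for all }t\in[0,T].
\]
\end{thm}

\begin{thm}\label{thm:generic}
Assume {\bf A0}--{\bf A2} and $\gamma u^0\in C^\infty([0,T]\times\Gamma)$. Let
$\mathcal G$ be the set of $g\in C^\infty(\Gamma)$ such that $w^0(0,\cdot)>0$ and
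$w^0$ has no zero on $\partial\Gamma$ at the time of first contact, if there is
one. For all $g$ in an open dense subset of $\mathcal G$, either $w^0>0$ on
$[0,T]\times\Gamma$ or {\bf A3} holds. In particular, \eqref{system} has a
conservative weak solution for all these $g$.
\end{thm}

The proof of Theorem \ref{thm:main} has four steps.
\begin{itemize}
\item[\bf Step 1] We compute the response to concentrated moving pressures. At
the speed $\bar c$, they lower $J$ and raise $\cE$ by $K$ times as much.
\item[\bf Step 2] We construct a pressure $p\ge0$ with $w>0$ and $\cE+KJ<0$ on a
short interval $(t_0,t_1]$.
\item[\bf Step 3] We continue it up to time $T$, keeping these inequalities.
\item[\bf Step 4] We iterate Step 1 so that $J\to0$ and $\cE\to\Theta$.
\end{itemize}

\subsection{Preliminary lemmas}
Fix finitely many smooth vector fields $Z_i$, supported near $\partial\Omega$ and
away from $\Gamma_D$, which satisfy $Z_iz=0$ and span the tangent spaces along
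$\Gamma$. They act componentwise on vector-valued functions.

\begin{lem}\label{lem:lin}
Let $y$ solve, with zero initial data,
\[
(y_{tt},v)+a(y,v)=(F,v)+\int_\Gamma b\cdot v+\langle B,v\rangle\qquad\forall v\in V,
\]
where $F,b,B$ are smooth in time and vanish near $t=0$. Let $s,t\le T+1$, suppose
that $b|_{[0,t]}$ is supported in a time interval of length $s$, and set
$N_t(F,b)=\int_0^t\bigl(\|F\|+s^{1/2}|b_t|_0\bigr)$. Then
\begin{equation}\label{lin1}
\en{y(t)}\le CN_t(F,b)+C\int_0^t\|B_t\|_{V'} .
\end{equation}
If moreover $B=0$, $F$ has values in $H^1$, and $b$ is smooth with compact
support in $\Gamma^\circ$, then
\begin{equation}\label{lin2}
|\gamma y(t)|_{3/2}\le CN_t(F,b)+C\sum_iN_t(Z_iF,Z_ib)+C\int_0^t\|y_t\|_{H^1}.
\end{equation}
\end{lem}
\begin{proof}
By linearity we treat the three data separately. For $F$ and $B$, \eqref{lin1}
is the standard energy estimate, with Korn's inequality and an integration by
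parts in time for $B$. For $b$, let $M=\sup_{[0,t]}\en{y}$. The solution vanishes
before the interval carrying $b$. On this interval $\|y\|\le sM$, hence
$\|y\|_{L^2(\Gamma)}\le C\|y\|^{1/2}\|y\|_{H^1}^{1/2}\le Cs^{1/2}M$. The identity
$E[y]=\int_\Gamma b\cdot y-\iint b_t\cdot y$ then gives $M^2\le CMN_t(0,b)$.

For \eqref{lin2}, let $Z=Z_i$. Local elliptic regularity gives
$Zy\in C^\infty(V)$. Test the equation with $-Zv-(\diver Z)v$, for $v\in V$ smooth
near the support of $Z$. Since $Z$ is tangent to $\partial\Omega$, integration by
parts shows that $Zy$ solves the same problem with data $ZF$, $Zb+mb$ and
$B=\mathcal Cy$. Here $m$ is a smooth function and $\mathcal C:V\to V'$ is a
bounded operator, both independent of time. Apply \eqref{lin1} to $y$ and to
each $Z_iy$, and take traces.
\end{proof}

We need smoothing operators on $\Gamma$ which preserve positivity. Split a
measure by a partition of unity, and convolve each piece in a chart with a
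mollifier of width $\delta$. In boundary charts, take the mollifier supported in
the open half-space. This gives
\[
S_\delta\nu=\int_\Gamma\varrho_\delta(\cdot,x)\,d\nu(x)\in C_c^\infty(\Gamma^\circ),
\]
where $\varrho_\delta(\cdot,x)$ is a probability density, bounded by
$C\delta^{1-d}$ and supported within distance $C\delta$ of $x$. These operators
also act on $X$, where they converge strongly to the identity.

For $q\in X$, define the static response $\cN q\in V$ by
$a(\cN q,v)+(\cN q,v)=\langle q,\gamma v\rangle$ for all $v\in V$. The next lemma
removes a penetration which is small in $H^{1/2}$, though not uniformly small.

\begin{lem}\label{lem:cap}
Let $m\in C^0(\Gamma)$ satisfy $0\le m\le\bar v$ a.e., with
$|\bar v|_{1/2}\le\eps$ and $\eps>0$. Then there is a nonnegative
$q\in C_c^\infty(\Gamma^\circ)$ such that $\|q\|_X\le C\eps$ and
$\gamma\cN q\ge m-C\eps$ on $\Gamma$.
\end{lem}
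\begin{proof}
Let $Iq(x)=\int_\Gamma k(|x-x'|)q(x')\,dx'$, where $k(r)=1/r$ if $d=3$, and
$k(r)=\log(r_0/r)$ with $r_0$ large if $d=2$. We use three classical facts, see
\cite{HW}. First, $\|q\|_X^2\le C\langle q,Iq\rangle$. Second, $I$ is a classical
pseudodifferential operator whose principal symbol is a positive multiple of
$|\xi|^{-1}$. Third, away from $\Gamma_D$ the same is true of $\gamma\cN$, whose
principal symbol is the static half-space compliance
$(\lambda+2\mu)/(2\mu(\lambda+\mu)|\xi|)$. Hence, for some $c_0>0$, the operator
$\gamma\cN-c_0I$ has order $-2$ and maps $X$ continuously into
$H^{3/2}(\Gamma)\subset C^0(\Gamma)$. It is therefore enough to obtain
$c_0Iq>m$.

Suppose that no nonnegative $q\in C_c^\infty(\Gamma^\circ)$ with
$\|q\|_X\le\Lambda$ has this property. By the Hahn--Banach theorem, there is a
probability measure $\nu$ on $\Gamma$ with $c_0\int Iq\,d\nu\le\int m\,d\nu$ for
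all these $q$. Let $\nu_\delta=S_\delta\nu$. The support property and the upper
bound of $\varrho_\delta$ give
\[
\int I\nu_\delta\,d\nu\ge\frac1C\iint k(\max\{|x-x'|,\delta\})\,d\nu\,d\nu
\ge\frac1C\langle\nu_\delta,I\nu_\delta\rangle\ge c_1\|\nu_\delta\|_X^2 ,
\]
with $c_1>0$ independent of $\nu$ and $\delta$. Choose
$q=\Lambda\nu_\delta/\|\nu_\delta\|_X$. Since $m$ is continuous, we obtain
\[
c_0c_1\Lambda\|\nu_\delta\|_X\le\int_\Gamma m\nu_\delta+o(1)\le\eps\|\nu_\delta\|_X+o(1)
\qquad\text{as }\delta\to0 .
\]
As $\|\nu_\delta\|_X\ge|1|_{1/2}^{-1}$, this is impossible for
$\Lambda=2\eps/(c_0c_1)$.
\end{proof}

\subsection{Step 1: Concentrated moving pressures}
Every point of $\Gamma^\circ$ has a neighbourhood $O$ carrying a smooth function
$\psi$ with $|\nabla_\Gamma\psi|=1$, for instance the geodesic distance from a
nearby point. Let $\phi=\psi(x')-ct$ with $c\in(c_R,c_s)$. For $0<r<1$ set
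\[
\Pi_r(\vartheta)=1+2\sum_{m\ge1}r^m\cos m\vartheta,\qquad
\Lambda_r(\vartheta)=2\sum_{m\ge1}\frac{r^m}m\cos m\vartheta
=-\log|1-re^{i\vartheta}|^2 .
\]
The Poisson kernel $\Pi_r$ is positive and has mean one. Given $L>0$ and $k\ge1$,
we take $r=1-e^{-Lk}$. Then
\begin{equation}\label{kernel}
-\frac{\log4}k\le\frac{\Lambda_r}k\le2L,\qquad
\frac1{2\pi k}\int_0^{2\pi}\Pi_r\Lambda_r=\frac2k\sum_{m\ge1}\frac{r^{2m}}m
\to2L\quad\text{as }k\to\infty .
\end{equation}
We shall use the following averaging property, which is a consequence of the
coarea formula. Let $H_k$ be $2\pi$-periodic functions, bounded in
$L^1(0,2\pi)$, whose means tend to $\bar H$. Then, for
$\zeta\in C^0_c([0,T]\times O)$,
\begin{equation}\label{average}
\int_\Gamma\zeta H_k(k\phi)\to\bar H\int_\Gamma\zeta\qquad\text{uniformly in }t .
\end{equation}

\begin{lem}\label{lem:spike}
Let $A\in C_c^\infty((0,T]\times O)$ and $y_k=y[A(\Pi_r(k\phi)-1)]$. As
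$k\to\infty$, uniformly in $t\in[0,T]$,
\begin{equation}\label{spike}
\Bigl|\gamma y_k+\frac{\kappa(c)}kA\Lambda_r(k\phi)\Bigr|_\infty\to0,\qquad
E[y_k]\to e(c)L\int_\Gamma A^2,\qquad \|y_k\|\to0 .
\end{equation}
Moreover, for each fixed $u\in\cW$, both $E[u+y_k]-E[u]-E[y_k]$ and
$\cE[u+y_k]-\cE[u]-E[y_k]$ tend to zero uniformly.
\end{lem}
\begin{proof}
\emph{Part I: one frequency.} Regard $\Phi$ from \eqref{profile} as a vector in
the frame $(\nabla_\Gamma\psi,-n)$. Let $\chi(z)$ be a cutoff with small support,
equal to one near $z=0$. We claim that, for $\omega\ge1$,
\begin{equation}\label{wkb}
y[Ae^{i\omega\phi}]=\omega^{-1}\chi Ae^{i\omega\phi}\Phi(\omega z)+R_\omega,\qquad
\en{R_\omega}\le C\omega^{-3/2},\quad|\gamma R_\omega|_\infty\le C\omega^{-2}.
\end{equation}
This is the usual boundary layer expansion in the elliptic region, cf.\
\cite{Ta}. Insert
\[
\chi e^{i\omega\phi}\sum_{j=0}^{j_1}\omega^{-1-j}\Phi_j(t,x',\omega z),\qquad\Phi_0=A\Phi,
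\]
in the equations, and expand the coefficients in powers of $z$. The leading
terms cancel by Section \ref{sec:half}. At each further order, $\Phi_j$ must solve
the same system of ordinary differential equations, with a source and a boundary
traction determined by the preceding terms. This system has constant
coefficients and an invertible leading matrix. Hence it maps the space of
functions $P_1(z)e^{-\alpha z}+P_2(z)e^{-\beta z}$, with $P_1,P_2$ polynomials,
onto itself. The traction is then adjusted by a decaying homogeneous solution.
We obtain exponentially decaying profiles $\Phi_j$, smooth in $(t,x')$ and
supported in the support of $A$.

The terms with $j\ge1$ obey the bounds for $R_\omega$. For $j_1$ large, the
residuals in $\Omega$ and on $\Gamma$ are $O(\omega^{-2})$ together with their
derivatives up to order two. Lemma \ref{lem:lin}, applied to the error and to its
time derivative, gives \eqref{wkb}.

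\emph{Part II: summation.} Multiply \eqref{wkb} with $\omega=mk$ by $2r^m$, take
real parts and sum over $m\ge1$. The remainders sum to $O(k^{-3/2})$ in both
norms, uniformly in $r$. This proves the first limit in \eqref{spike}. The third
follows because the leading term in \eqref{wkb} is $O(\omega^{-3/2})$ in $H$.

For the same reason, derivatives falling on $\chi A$ or on the frame contribute
$O(k^{-3/2})$ in $L^2(\Omega)$. Without them the energy density is
$\chi^2A^2Q_r(k\phi,kz)$, where $Q_r\ge0$ is the energy density of the
corresponding wave in the half-space. By Parseval's identity, the mean of
$Q_r(\cdot,z)$ is $\sum_mr^{2m}Q(mz)$. Thus
$H_k=k^{-1}\int_0^\infty Q_r(\cdot,z)\,dz$ has mean
$e(c)k^{-1}\sum_mr^{2m}/m$, which tends to $e(c)L$. The product of $\chi^2$ and
the Jacobian of $(x',z)$ is $1+O(z)$, and the term $O(z)$ gives a function of mean
$O(k^{-2})$. The second limit now follows from \eqref{average}.

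Finally, for $v\in C_c^\infty(\Omega)$ we have
$(\partial_t^2y_k,v)=(y_k,\diver\sigma(v))\to0$. Hence
$(y_k,\partial_ty_k)\rightharpoonup0$ in $V\times H$, uniformly in time. The last
assertion follows, since $(u,u_t)$ and $f$ have compact ranges.
\end{proof}

\subsection{Step 2: The onset of the impact}
\begin{lem}\label{lem:onset}
There are $t_1\in(t_0,T)$, $C_1>0$ and a bounded pressure $p_*$, zero for
$t\le t_0$, smooth for $t>t_0$ and supported in a compact subset of
$\Gamma^\circ$, with the following properties. On $[0,T+1]$, the function
$y_*=y[p_*]$ belongs to $C^0(V)\cap C^1(H)$, its trace $\gamma y_*$ is
continuous, and
\begin{equation}\label{holder}
|\gamma y_*(t)-\gamma y_*(t')|_\infty\le C_1|t-t'|^{1/2}.
\end{equation}
On $(t_0,t_1]$ we have $p_*\ge0$, $w[p_*]>0$ and $\cE[p_*]+KJ[p_*]<0$.
\end{lem}
\begin{proof}
In this proof time is measured from $t_0$. Let $v_0=-w^0_t(0,x_0)>0$. By Morse's
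lemma there are coordinates $\xi$ centred at $x_0$ in which
\begin{equation}\label{morse}
w^0=v_0(|\xi|^2-t)+O(t^2+t|\xi|).
\end{equation}

\emph{Part I: the pressure.} Let $G_0$ be smooth and convex, with $G_0(Y)=0$ for
$Y\le-1$ and $G_0(Y)=Y$ for $Y\ge1$. For $\eta\in(0,1/2)$, to be fixed in Part
III, put $G(Y)=\eta^2+\eta G_0(Y/\eta-\eta)$. Then $G\ge\max\{\eta^2,Y\}$ and
$0\le G'\le1$. Moreover $G=\eta^2$ for $Y\le-\eta$ and $G=Y$ for $Y\ge2\eta$. For
small $t>0$ define the target gap $\bar w$ and the indentation $D$ by
\[
Y=\frac{w^0}{v_0t},\qquad\bar w=v_0t\,G(Y),\qquad D=\bar w-w^0 .
\]
By {\bf A3} and \eqref{morse}, $D$ is supported in $\{|\xi|\le2\sqrt t\}$, and
\begin{equation}\label{symbol}
|\partial_t^l\partial_\xi^{\,l'}D|\le C_{l,l'}\,t^{1-l-|l'|/2}.
\end{equation}
Furthermore,
\[
D_t=v_0(G-Y)+(1-G')(v_0Y-w^0_t)\ge0 .
\]
Indeed, $-w^0_t\ge v_0/2$ on the support of $D$. So both terms are nonnegative if
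$Y\ge-1/2$, while $D_t=v_0\eta^2-w^0_t$ if $Y\le-1/2$.

Take a dyadic partition of unity $\chi_s(t)$, $s=2^{-j}$, with $\chi_s$ supported
in $[s/2,2s]$. For $s\le s_0$, with $s_0$ small, set $D_s=\chi_sD$,
$p_s=c_p\partial_tD_s$ and $y_s=y[p_s]$. Define $p_*=\sum_sp_s$. Then
$p_*=c_pD_t\ge0$ for $0<t\le s_0$.

\emph{Part II: the response.} The pressure $p_s$ acts for a time $O(s)$ on an
area $O(s^{2\theta})$. By \eqref{symbol} and Lemma \ref{lem:lin}, at all times
\[
\en{\partial_t^ly_s}\le Cs^{\theta+\frac12-l}\quad(l\le2),\qquad
|\gamma\partial_t^ly_s|_{3/2}\le Cs^{\theta-\frac12-l}\quad(l\le1).
\]
Hence $y_*=\sum_sy_s$ converges in $C^0(V)\cap C^1(H)$, and \eqref{agmon} gives
\begin{equation}\label{dyadic}
|\gamma y_s|_\infty\le Cs^{1/2},\qquad|\gamma\partial_ty_s|_\infty\le Cs^{-1/2}.
\end{equation}
Using the first bound for $s\le|t-t'|$ and the second for $s>|t-t'|$, we get the
continuity of $\gamma y_*$ and \eqref{holder}.

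Next we prove that
\begin{equation}\label{track}
|w[p_*](t)-\bar w(t)|_\infty=o(t)\qquad\text{as }t\downarrow0 .
\end{equation}
Only the terms with $s\le2t$ matter. Compare $y_s$ with the longitudinal pulse
$\bar y_s=-n(x')D_s(t-z/c_p,x')$, for which $\gamma\bar y_s=D_s$. In
$\partial_t^2\bar y_s-\diver\sigma(\bar y_s)$ the terms containing
$\partial_t^2D_s$ cancel. What remains is $O(s^{-1/2})$, on a set of volume
$O(s^{1+2\theta})$. On the boundary,
\[
\sigma(\bar y_s)n+p_sn=O(|D_s|+|\nabla_\Gamma D_s|)=O(s^{1/2}).
\]
Therefore $r_s=y_s-\bar y_s$ solves the problem of Lemma \ref{lem:lin} with
$N_t\le C(ts^\theta+s^{1+\theta})\le Cts^\theta$. Applying $\partial_t$ to its
data costs a factor $s^{-1}$, and applying $Z_i$ costs $s^{-1/2}$. Thus
\[
|\gamma r_s(t)|_{1/2}\le Cts^\theta,\qquad
|\gamma r_s(t)|_{3/2}\le Cts^\theta\bigl(s^{-1/2}+t/s\bigr),
\]
and \eqref{agmon} yields
$|\gamma r_s(t)|_\infty\le Ct(s^{1/2}+t)^\theta\le Ct^{1+\theta/2}$. We use this
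bound for the $O(|\log t|)$ values of $s$ in $[t^4,2t]$. For $s<t^4$ we have
$D_s(t)=0$, and by \eqref{dyadic} these terms sum to $O(t^2)$. This proves
\eqref{track}. Since $\bar w\ge v_0\eta^2t$ on all of $\Gamma$, we conclude that
$w[p_*]>0$ for small $t>0$.

\emph{Part III: the energy.} We have $|p_*|\le C$ and $|\partial_tp_*|\le C/t$ on
an area $O(t^{2\theta})$. So \eqref{work}, with $t'\downarrow0$, and
\eqref{track} give
\[
J(t)=\int_\Gamma p_*\bar w+o(t^{1+2\theta}),\qquad
\cE(t)=\int_0^t\!\!\int_\Gamma p_*\bar w_t+o(t^{1+2\theta}).
\]
Put $\xi=\sqrt t\,\hat\xi$ and $G_1(Y)=G(Y)-(1+Y)G'(Y)$. By \eqref{morse},
uniformly for $|\hat\xi|\le2$,
\[
Y\to|\hat\xi|^2-1,\qquad\bar w_t\to v_0G_1,\qquad p_*\to c_pv_0(1+G_1)
\qquad\text{as }t\downarrow0 .
\]
Consequently, with a constant $c_2>0$,
\begin{equation}\label{budget}
\cE(t)+KJ(t)=c_2t^{1+2\theta}\left(\frac1{1+2\theta}\int(1+G_1)G_1\,d\hat\xi
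+K\int(1+G_1)G\,d\hat\xi+o(1)\right),
\end{equation}
where the integrands are evaluated at $Y=|\hat\xi|^2-1$. For $Y\le-\eta$ we have
$G=G_1=\eta^2$, and for $Y\ge2\eta$ we have $1+G_1=0$. In the remaining layer,
$G=O(\eta)$ and $G_1=-G_0'(Y/\eta-\eta)+O(\eta)$. Therefore
\[
\int(1+G_1)G_1\,d\hat\xi=-\frac\eta2|S^{d-2}|\int_{-1}^1G_0'(1-G_0')+O(\eta^2),\qquad
\int(1+G_1)G\,d\hat\xi=O(\eta^2).
\]
The integral of $G_0'(1-G_0')$ is positive. We fix $\eta$ so small that the sum of
the two integral terms in \eqref{budget} is negative, and then take $t_1$ close
enough to $t_0$.
\end{proof}

\subsection{Step 3: Continuation up to the final time}
For $\tau\in(t_0,T]$, let $\cP_\tau$ be the set of pressures $p\ge0$ on
$[0,\tau]\times\Gamma$ such that
\[
p-p_*\in C_c^\infty((t_0,\tau]\times\Gamma^\circ),\qquad
w[p]>0\ \text{ on }(t_0,\tau]\times\Gamma .
\]
For such $p$ the functions $w$, $J$ and $\cE$ are continuous. Lemma
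\ref{lem:onset} gives $p_*\in\cP_{t_1}$. We first show that a pressure can be
switched off at little cost.

\begin{lem}\label{lem:off}
Let $p\in\cP_{\tau'}$, $t_0<\tau<\tau'$ and $\eps>0$. For all small $\delta>0$
there is $p'\in\cP_{\tau+\delta}$, equal to $p$ up to time $\tau$ and to zero near
$\tau+\delta$, such that
\[
\cE[p']\le\cE[p](\tau)+\eps,\qquad J[p']\le J[p](\tau)+\eps\qquad
\text{on }[\tau,\tau+\delta].
\]
\end{lem}
\begin{proof}
Let $q=\zeta((t-\tau)/\delta)p$, where $0\le\zeta\le1$ is smooth, $\zeta=0$ on
$(-\infty,0]$ and $\zeta=1$ on $[1/2,\infty)$. On $[\tau,\tau+\delta]$, estimate
\eqref{lin1} gives $\en{y[q]}\le C\delta^{1/2}$ and
$\en{\partial_ty[q]}\le C\delta^{-1/2}$. Then \eqref{lin2} gives
$|\gamma y[q]|_\infty\le C\delta^{1/2}$. Take $p'=p-q$.
\end{proof}

The next lemma continues the motion, with $J$ small, until a definite amount of
energy has been lost.

\begin{lem}\label{lem:cont}
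There is a constant $C_2$, depending only on the data and on $C_1$, with the
following property. Let $\tau<T$ and $\eps\in(0,1)$, and let $p\in\cP_\tau$ vanish
near $\tau$ and satisfy $\cE\le0$. Then there are $\tau'\in(\tau,T]$ and an
extension of $p$ in $\cP_T$ such that
\[
\cE\le\cE(\tau)+\eps,\qquad J\le C_2\eps^{1/4}\qquad\text{on }[\tau,\tau'],
\]
and either $\tau'=T$ or $\cE(\tau')\le\cE(\tau)-2\eps$.
\end{lem}
\begin{proof}
By the inequalities of Gronwall and Korn, every motion with the given initial data
and $\cE\le0$ satisfies $\en{u}\le M$ up to time $T+1$, where $M$ depends only on
the data.

Extend $p$ by zero, and let $\hat u=u[p]$ and $\hat w=w[p]$. Choose $\ell>0$ with
$\tau+3\ell<T$ and $\hat w>0$ on $[\tau,\tau+3\ell]\times\Gamma$. A subscript $h$
denotes convolution in time with $\rho_h=h^{-1}\rho(\cdot/h)$, where $h<\ell$ and
$\rho$ is a mollifier on $(-1,1)$ with $|\rho'|^2\le C\rho$. The trace of
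$\hat u-y_*$ belongs to $C^1(H^{1/2})\cap C^0(H^{3/2})$. By \eqref{agmon}, its
modulus of continuity in time, with values in $L^\infty$, is $o(h^{1/2})$.
Together with \eqref{holder}, this gives for small $h$
\begin{equation}\label{mismatch}
|\hat w-\hat w_h|_\infty\le\eta_h/2\quad\text{on }[\tau,T],\qquad
\eta_h:=4C_1h^{1/2}\le\min_{[\tau,\tau+3\ell]\times\Gamma}\hat w .
\end{equation}

\emph{Part I: penalization.} Let $U^k=\hat u$ up to time $\tau+3\ell$. Afterwards,
let $U^k$ solve the equation in \eqref{linear} with the pressure
$P^k=k(\eta_h-W^k)_+$, where $W^k=g+\gamma U^k$. We set $P^k=0$ at earlier times.
Since $\gamma:V\to L^2(\Gamma)$ is compact, the Galerkin method gives a solution
with
\begin{equation}\label{penalty}
\cE[U^k](t)+\frac k2|(\eta_h-W^k(t))_+|_0^2\le\cE[p](\tau)\qquad(\tau\le t\le T+1).
\end{equation}
Along a subsequence, $U^k\to U$ weakly$^*$ in $L^\infty(V)\cap W^{1,\infty}(H)$ and
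strongly in $C^0(H)$. For $t\ge\tau$ we have $W=g+\gamma U\ge\eta_h$. On
$[\tau+\ell,T]$,
\begin{equation}\label{moll}
\langle P^k_h,\gamma v\rangle=(\partial_t^2U^k_h-f_h,v)+a(U^k_h,v)\qquad\forall v\in V .
\end{equation}
Hence $P_h^k(t)\rightharpoonup\tilde p(t)$ in $X$, where
$\tilde p\in C^\infty([0,T];X)$ is nonnegative and vanishes for $t\le\tau+2\ell$.
Let
\[
\tilde u=u[p+\tilde p]=\hat u+(U-\hat u)_h,\qquad\tilde w=g+\gamma\tilde u .
\]
By \eqref{mismatch}, $\tilde w(t)\ge\eta_h/2$ a.e.\ on $\Gamma$ for all
$t\in[\tau,T]$.

\emph{Part II: $J$ is controlled by the loss of energy.} Let
$\mathcal R(t)=\cE[p](\tau)-\cE[\tilde u](t)$. This function is continuous and
vanishes on $[\tau,\tau+2\ell]$. For $t\in[\tau+\ell,T]$ set
\[
\cV^k(t)=\int\rho_h(t-s)\|\partial_tU^k(s)-\partial_tU^k_h(t)\|^2ds,\qquad
\cV=\limsup_{k\to\infty}\cV^k .
\]
Since $E$ is a nonnegative quadratic form,
$\frac12\cV^k\le(E[U^k])_h-E[U^k_h]$. We use \eqref{penalty} in the first term
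and weak lower semicontinuity in the second. After an integration by parts in
time, the work of $f$ is continuous with respect to convergence in $C^0(H)$.
Moreover $\|\tilde u-U\|\le Ch$, and
$\en{\tilde u-U_h}=\en{\hat u-\hat u_h}\to0$ uniformly. It follows that
\begin{equation}\label{variance}
0\le\cV(t)\le2\mathcal R(t)+o(1)\qquad\text{as }h\to0,\text{ uniformly in }t .
\end{equation}
Let $\tau'$ be the first time after $\tau$ at which $\mathcal R=3\eps$, or
$\tau'=T$ if there is none. For small $h$ we have $\mathcal R\ge-\eps/2$ on
$[\tau,T]$ and $\cV\le7\eps$ on $[\tau+\ell,\tau']$.

Fix $t\in[\tau+\ell,\tau']$ and test the equation for $U^k$ with
$\varphi(s)=\rho_h(t-s)(U^k_h(t)-U^k(s))$. As $P^k(W^k-\eta_h)\le0$ and
$\int\varphi'\,ds=0$, we find
\begin{align*}
\langle P^k_h(t),W^k_h(t)-\eta_h\rangle&\le\int\langle P^k,\gamma\varphi\rangle\,ds\\
&=\int\Bigl(-\bigl(\partial_tU^k(s)-\partial_tU^k_h(t),\varphi'\bigr)
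+a(U^k,\varphi)-(f,\varphi)\Bigr)ds .
\end{align*}
The integral of $a(U^k,\varphi)$ is nonpositive by Jensen's inequality. Also
$\|\varphi\|\le Ch\rho_h$ and $\|\varphi'\|\le C(h|\rho_h'|+\rho_h)$. So the
right-hand side is at most $C(\cV^k(t)^{1/2}+h)$. By \eqref{moll}, the left-hand
side equals
\[
\langle P_h^k,g-\eta_h\rangle+(\partial_t^2U^k_h-f_h,U^k_h)+a(U^k_h,U^k_h).
\]
As $k\to\infty$, the first two terms converge and the third is lower
semicontinuous. Thus
\begin{equation}\label{cost1}
\langle\tilde p,W_h-\eta_h\rangle\le C(\eps^{1/2}+h).
\end{equation}

To bound the total force, choose $v\in V$ with $\gamma v=1$, supported in a
boundary layer of width $h_1=h\eps^{-1/2}$, such that $\|v\|\le Ch_1^{1/2}$ and
$\|v\|_{H^1}\le Ch_1^{-1/2}$. Since
$\|\partial_t^2U^k_h\|\le Ch^{-1}(\cV^k)^{1/2}$, equation \eqref{moll} gives, for
small $h$,
\begin{equation}\label{cost2}
\langle\tilde p,1\rangle\le C\bigl(h^{-1}\eps^{1/2}h_1^{1/2}+h_1^{-1/2}\bigr)
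\le Ch^{-1/2}\eps^{1/4}.
\end{equation}
We now fix $h\le\eps$ small enough for all these estimates. By \eqref{mismatch},
\eqref{cost1} and \eqref{cost2},
\[
\langle\tilde p,\tilde w\rangle\le\langle\tilde p,W_h-\eta_h\rangle
+\tfrac32\eta_h\langle\tilde p,1\rangle\le C\eps^{1/4}\qquad\text{on }[\tau,\tau'],
\]
where $C$ depends only on the data and on $C_1$.

\emph{Part III: smoothing in space.} As $\delta\to0$, we have
$S_\delta\tilde p\to\tilde p$ in $C^2(X)$. By \eqref{lin1},
$y^\delta=y[S_\delta\tilde p-\tilde p]$ tends to zero in $C^1(V)$. Therefore
\[
\bar v_\delta(x)=\int_\tau^T|\gamma y_t^\delta(t,x)|\,dt
\]
tends to zero in $H^{1/2}(\Gamma)$. The function
\[
m_\delta(x)=\max_{\tau\le t\le T}\bigl(\eta_h/2-w[p+S_\delta\tilde p](t,x)\bigr)_+
\]
is continuous, and $m_\delta\le\bar v_\delta$ a.e. Lemma \ref{lem:cap} provides
smooth $q_\delta\ge0$ with $\|q_\delta\|_X\to0$ and
$\gamma\cN q_\delta\ge m_\delta-o(1)$.

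Let $0\le\zeta(t)\le1$ be smooth, zero for $t\le\tau+\ell$ and one for
$t\ge\tau+2\ell$. The function $y[\zeta q_\delta]-\zeta\cN q_\delta$ solves the
problem of Lemma \ref{lem:lin} with $F=(\zeta-\zeta'')\cN q_\delta$ and $b=B=0$.
So it tends to zero in $\cW$, and its trace tends to zero uniformly. Set
$p'=p+S_\delta\tilde p+\zeta q_\delta$. For $t\ge\tau+2\ell$, the definition of
$m_\delta$ gives $w[p']\ge\eta_h/2-o(1)$. For $\tau\le t\le\tau+2\ell$, we have
$w[p']\ge\hat w-o(1)$. Thus $p'\in\cP_T$ for small $\delta$. Finally,
$p'-p\to\tilde p$ in $C^0(X)$ and $u[p']\to\tilde u$ in $\cW$. Hence $J$ and
$\cE$ converge uniformly, and the lemma follows from Part II.
\end{proof}

\begin{lem}\label{lem:sub}
There is $\underline p\in\cP_T$ such that
$\cE[\underline p]+KJ[\underline p]<0$ on $(t_0,T]$.
\end{lem}
\begin{proof}
Fix $\tau_0\in(t_0,t_1)$. By Lemma \ref{lem:onset}, we can choose $\eps\in(0,1)$
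with
\[
\cE[p_*](\tau_0)+2\eps+K\bigl(J[p_*](\tau_0)+C_2\eps^{1/4}+\eps\bigr)<0 .
\]
Starting from $p_*$ at time $\tau_0$, apply Lemma \ref{lem:off} and then Lemma
\ref{lem:cont}. If the resulting time $\tau'$ is less than $T$, repeat the two
operations from $\tau'$. Each cycle which does not reach $T$ lowers $\cE$ by at
least $\eps$. Hence, at all times after $\tau_0$,
\[
\cE\le\cE[p_*](\tau_0)+2\eps<0,\qquad J\le J[p_*](\tau_0)+C_2\eps^{1/4}+\eps .
\]
Since $\en{u}\le M$, the function $\cE$ is bounded below in terms of the data. So
$T$ is reached after finitely many cycles.
\end{proof}

\subsection{Step 4: Iteration and passage to the limit}
Set $\Theta_*=\frac12(\cE[\underline p]+KJ[\underline p])$, and let $\Theta$ be
continuous with $\Theta_*\le\Theta\le0$. For $p\in\cP_T$ write
$\Delta[p]=\Theta-\cE[p]$. We call $p$ a \emph{subsolution} if
\[
\Delta[p]>KJ[p]\qquad\text{on }(t_0,T].
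\]
Both sides vanish on $[0,t_0]$. By Lemma \ref{lem:sub}, $\underline p$ is a
subsolution. Let $N=d+1$.

\begin{lem}\label{lem:iter}
For every subsolution $p$ and every $\eps>0$, there is a subsolution $p''$ such
that
\[
\max\Delta[p'']\le\Bigl(1-\frac1{4N}\Bigr)\max\Delta[p],\qquad
\en{u[p'']-u[p]}^2\le C\max\Delta[p],\qquad\|u[p'']-u[p]\|\le\eps
\]
on $[0,T]$. The constant $C$ does not depend on $p$ or $\eps$.
\end{lem}
\begin{proof}
Let $w,J,\Delta$ refer to $p$, and let $S=\Delta-KJ$. Choose $t_0<t''<t'$ such
that $\Delta\le\frac12\max\Delta$ on $[0,t']$. All perturbations below vanish for
$t\le t''$, so nothing changes at those times. On $[t'',T]$, both $S$ and $w$ are
bounded below by positive constants. We denote by $\delta$ any error which can be
made as small as we wish, uniformly in time.

\emph{Part I: lowering $J$.} Let $0\le\zeta(t)\le1$ be smooth, zero for
$t\le t''$ and one for $t\ge t'$. Take a fine smooth partition of unity
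$\chi_j(t,x)$ on the support of $\zeta p$, with at most $N$ functions nonzero at
each point. Then $\sum_j\chi_j^2\ge1/N$ there. Let $w_j>0$ be the minimum of $w$ on
the support of $\chi_j$, and let $p_j$ be slightly larger than the maximum of $p$
on it. With $\kappa=\kappa(\bar c)$, set
\[
A_j=\zeta\chi_jp,\qquad L_j=\frac{w_j}{4\kappa p_j},\qquad
\Xi(t)=\sum_j2\kappa L_j\int_\Gamma A_j^2 .
\]
By uniform continuity, $pw-\delta\le p^2w_j/p_j\le pw$ on the support of
$\chi_j$. Hence
\begin{equation}\label{gain}
\frac{\zeta^2}{2N}J-\delta\le\Xi\le\frac12J .
\end{equation}

Apply Lemma \ref{lem:spike} with speed $\bar c$ to each pair $(A_j,L_j)$ in turn,
choosing the frequency $k_j$ large once the previous ones are fixed. Denote by
$\Pi^j$ and $\Lambda^j$ the corresponding functions $\Pi_r(k\phi)$ and
$\Lambda_r(k\phi)/k$. The new pressure is
\[
p'=p+\sum_jA_j(\Pi^j-1)=(1-\zeta)p+\sum_jA_j\Pi^j\ge0 ,
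\]
and $|w[p']-w+\kappa\sum_jA_j\Lambda^j|\le\delta$. By \eqref{kernel},
\[
\kappa\sum_jA_j\Lambda^j\le\sum_j2\kappa L_jA_j\le w/2 .
\]
So $p'\in\cP_T$. By \eqref{average}, $\int_\Gamma p'$ stays bounded and
$\int_\Gamma p'w\le J+\delta$. Since $\Lambda^j\ge-(\log4)/k_j$, all mixed
products have the favourable sign up to $\delta$. Using \eqref{kernel} and
\eqref{average} once more, we get
\[
J[p']\le\int_\Gamma p'w-\kappa\sum_j\int_\Gamma A_j^2\Pi^j\Lambda^j+\delta
\le J-\Xi+\delta .
\]
By Lemma \ref{lem:spike} and the definition of $K$, both $\cE[p']-\cE[p]$ and
$E[u[p']-u[p]]$ equal $K\Xi$ up to $\delta$. Moreover
$\|u[p']-u[p]\|\le\delta$.

\emph{Part II: adding energy.} Choose a smooth $\zeta_1(t)\ge0$, zero for
$t\le t''$, with $\zeta_1^2\le\frac23S$ everywhere and $\zeta_1^2\ge\frac12S$ on
$[t',T]$. Take $0\le\chi\in C_c^\infty(O)$ with $\int_\Gamma\chi^2=1$, and set
$A=\delta_1\zeta_1\chi$. Adding $A$ to $p'$ changes the motion in $\cW$, and the
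gap uniformly, by $O(\delta_1)$. We fix $\delta_1>0$ so that these changes are
negligible.

For $c\in(c_R,c_s)$ let $L=1/(e(c)\delta_1^2)$. By \eqref{resonance}, we can fix
$c$ so close to $c_R$ that $2\kappa(c)LA\le\frac12w[p'+A]$. Set
$p''=p'+A\Pi_r(k\phi)$ with $k$ large. As in Part I, we obtain $p''\in\cP_T$,
$J[p'']\le J[p']+\delta$ and $\|u[p'']-u[p']\|\le\delta$. Both
$\cE[p'']-\cE[p']$ and $E[u[p'']-u[p']]$ equal $\zeta_1^2$ up to $\delta$.

\emph{Part III: conclusion.} On $[t'',T]$ we have
\[
\Delta[p'']-KJ[p'']\ge S-\zeta_1^2-\delta\ge S/3-\delta>0 ,
\]
so $p''$ is a subsolution. On $[0,t']$ we have
$\Delta[p'']\le\frac12\max\Delta+\delta$. On $[t',T]$, estimate \eqref{gain} gives
\[
\Delta[p'']\le\Delta-\frac{KJ}{2N}-\frac S2+\delta\le\Bigl(1-\frac1{2N}\Bigr)\Delta+\delta .
\]
This proves the first bound. The other two follow from $K\Xi+\zeta_1^2\le\Delta$,
the estimates in $H$ and Korn's inequality.
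\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $p_0$ be a subsolution and $\eps>0$. Apply Lemma \ref{lem:iter} repeatedly,
with $2^{-i}\eps$ at the $i$-th step. We obtain subsolutions $p_i$ for which
$\max\Delta[p_i]$ decays geometrically. Hence $u^{(i)}=u[p_i]$ converges in $\cW$
to a function $u$ with $\|u-u[p_0]\|\le\eps$. This function takes the initial
data, and it satisfies $g+\gamma u\ge0$ and $\cE[u]=\Theta$. Moreover
$0\le J[p_i]\le\Delta[p_i]/K\to0$ uniformly. If $v\in\cW$ and $g+\gamma v\ge0$,
then
\[
\mathcal B_t(u^{(i)},v-u^{(i)})=\int_0^t\!\!\int_\Gamma p_i(g+\gamma v)-\int_0^tJ[p_i]
\ge-\int_0^tJ[p_i].
\]
Letting $i\to\infty$ gives \eqref{vi}.

Finally, let $0\le q\in C_c^\infty((t_0,T)\times\Gamma^\circ)$ be nonzero. For all
small $\delta\ge0$, the pressures $\underline p+\delta q$ are subsolutions, and
their motions are distinct. Each of these motions is a limit in $C^0([0,T];H)$ of
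weak solutions with $\cE=\Theta$. So there are infinitely many such solutions.
\end{proof}

\subsection{Generic obstacles}
\begin{proof}[Proof of Theorem \ref{thm:generic}]
Absence of contact is an open condition on $g$, and in that case $u^0$ is a
conservative solution. Condition {\bf A3} is open by compactness and the implicit
function theorem.

For density, let $g\in\mathcal G$ lead to contact. The function
$m(t)=\min_\Gamma w^0(t,\cdot)$ is Lipschitz. Hence it maps the set where $m'$
vanishes or does not exist to a null set. Therefore, for almost every small
$\delta>0$, the first time $t_\delta\in(0,T)$ at which $m=\delta$ satisfies
$m'(t_\delta)<0$. Let $x_\delta$ minimize $w^0(t_\delta,\cdot)$. As $\delta\to0$,
the time $t_\delta$ tends to the time of first contact, so
$x_\delta\in\Gamma^\circ$ for small $\delta$. The function $w^0(\cdot,x_\delta)-m$
has a minimum at $t_\delta$, whence $w^0_t(t_\delta,x_\delta)=m'(t_\delta)<0$.
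Thus $g-\delta+\delta|x-x_\delta|^2$ satisfies {\bf A3} at $(t_\delta,x_\delta)$,
and it tends to $g$ in $C^\infty(\Gamma)$.
\end{proof}

\section{Conclusion}
For every nondegenerate impact, the Signorini problem of linear elastodynamics
has global weak solutions which conserve energy exactly, and conservation does
not single out one of them. The geometry of the impact enters only through
\eqref{budget}. There, a layer of relative width $\eta$ absorbs an energy of order
$\eta$ at a cost of order $\eta^2$, and the surplus pays for all later contacts,
whatever their shape.

We have not treated degenerate first contacts, bodies initially in contact, or
data which merely have finite energy. Our energy balance is global in space. The
construction moves energy between different points of $\Gamma$, and we do not
claim that the solutions are limits of viscous approximations. Existence and
uniqueness under the stronger requirement of zero local energy flux through
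$\Gamma$ remain open.

\end{document}
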